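\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=30mm]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\np}{\mathbf n}
\newcommand{\cB}{\mathcal B}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\dist}{\operatorname{dist}}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=3pt}

\title[The threshold for travelling ground states]{The exact threshold for travelling ground states of the planar Heisenberg ferromagnet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We minimize the Dirichlet energy $E$ of degree-zero maps from the plane
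to the sphere at prescribed mass $N$ and momentum $P\neq0$. A minimizer
exists if and only if $P^2/N>\|Q\|_{L^2}^2$, where $Q$ is the ground state
of the planar cubic Schr\"odinger equation. This determines the transition
between spin waves and solitary waves that Cooper observed numerically in
1998. The transition is of second order, and the envelope of the
minimizers tends to $Q$. The main result is the sharp inequality $P^2<NE$
for $0<E\leq\|Q\|_{L^2}^2$, which needs no symmetry and no restriction on
the image. Its proof splits the energy into a Schr\"odinger part and a
Gross--Pitaevskii part, and controls the latter through the weighted
curvature areas of half-planes.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

We locate the point at which spin waves bind into a solitary wave in the
two-dimensional isotropic ferromagnet. The magnetization
$U:\R\times\R^2\to S^2$ solves the Landau--Lifshitz, or Schr\"odinger map,
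equation
\begin{equation}\label{eq:SM}
 \partial_tU=U\times\Delta U.
\end{equation}
Let $\np=(0,0,1)$ and $J=u\cdot(\partial_1u\times\partial_2u)$. For
degree-zero maps tending to $\np$ at infinity, the conserved energy, mass,
and momentum are
\[
 E(u)=\frac12\int|\nabla u|^2,\qquad
 N(u)=\int(1-u^3),\qquad P(u)=\int x_2J .
\]
The formula for $P$ is that of Papanicolaou--Tomaras \cite{PT}.
Section~\ref{sec:conv} extends it to
\[
 \cB=\{u\in\np+H^1(\R^2,\R^3):\ |u|=1,\ \deg u=0,\ E(u)<8\pi\}.
\]
Both $E$ and $K:=P^2/N$ are invariant under dilation. For $\kappa>0$, set
\begin{equation}\label{eq:m}
 m(\kappa)=\inf\{E(u):u\in\cB,\ u\not\equiv\np,\ K(u)=\kappa\}.
\end{equation}
We call a minimizer a \emph{ground state}. Its Euler--Lagrange equation is
\begin{equation}\label{eq:TW}
 u\times\Delta u=-v\,\partial_1u+\nu\,\np\times u .
\end{equation}
Translating $u$ with speed $v$, while rotating it about $\np$ with
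frequency $\nu$, gives a solitary wave of \eqref{eq:SM}.

Cooper \cite{Cooper} posed problem \eqref{eq:m}, following the
one-dimensional work of Tjon--Wright \cite{TW}, and studied it on a lattice.
In his computations, minimizing configurations spread out as free spin
waves when $P/\sqrt N<p^*$ and are localized when $P/\sqrt N>p^*$, with
$p^*\approx3.4$. He found the same value for plane waves with a radial
envelope, and suggested that unrestricted minimizers take this form at the
transition. To our knowledge, neither prediction has been proved.

The question also arises in the Cauchy problem. Solutions of
\eqref{eq:SM} with small energy are global \cite{BIKT1}, and equivariant
solutions scatter below the harmonic map energy $4\pi$ \cite{BIKT2}.
Tataru \cite{Tataru} conjectured global existence and scattering for all
degree-zero data below $8\pi$. Wei \cite{Wei} and Chung--Han \cite{CH}
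recently disproved the scattering assertion by constructing nonscattering
solutions below $4\pi$. The solitary waves of \cite{CH} fill an interval of
energies just above a limit determined by the cubic Schr\"odinger ground
state. For travelling waves with easy-plane anisotropy, see \cite{JLW}.

Constructions of this kind bound the threshold from above. The remaining
issue is whether some other configuration, possibly of large amplitude,
binds at a lower energy. We show that none does. Let $Q$ be the positive
radial solution of $-\Delta Q+Q=Q^3$ in $H^1(\R^2)$, and put
\[
 M=\|Q\|_{L^2}^2\approx11.70 .
\]

\begin{theorem}[Existence criterion]\label{thm:main}
Let $\kappa>0$. A ground state exists if and only if $\kappa>M$.
More precisely:
\begin{enumerate}
\item If $\kappa\leq M$, then $m(\kappa)=\kappa$ and the infimum is not attained.
\item If $\kappa>M$, then $M<m(\kappa)<\min\{\kappa,8\pi\}$ and the infimum
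is attained. Every ground state is smooth and solves \eqref{eq:TW} with
$v\neq0$ and $\nu>v^2/4$.
\end{enumerate}
\end{theorem}

Thus $p^*=\|Q\|_{L^2}\approx3.42$. The main new point is the necessity of
the condition $\kappa>M$. It comes from the following inequality.

\begin{theorem}[Sharp energy--momentum inequality]\label{thm:ineq}
Every nonconstant $u\in\cB$ satisfies
\begin{equation}\label{eq:sharp}
 E(u)>\min\{K(u),M\}.
\end{equation}
In particular, $P(u)^2<N(u)E(u)$ whenever $0<E(u)\leq M$. This implication
fails if $M$ is replaced by a larger number.
\end{theorem}

To describe the transition, write
\begin{equation}\label{eq:polar}
 u=(2fg\cos\theta,\ 2fg\sin\theta,\ g^2-f^2),\qquad
 f=\tfrac12|u-\np|,\quad g=\tfrac12|u+\np|,
\end{equation}
and set $r=\int f^4/\int f^2$. After a dilation and a reflection, a ground
state has $P=N=\kappa$.

\begin{theorem}[The transition]\label{thm:transition}
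There is $C>0$ such that, for $\kappa>M$ sufficiently close to $M$, every
ground state with $P=N=\kappa$ satisfies
\[
 C^{-1}\leq\frac{\kappa-m(\kappa)}{(\kappa-M)^2}\leq C,\qquad
 C^{-1}\leq\frac r{\kappa-M}\leq C,\qquad
 \int f^2|g^2\nabla\theta-e_1|^2\leq Cr^2 .
\]
As $\kappa\downarrow M$, suitable translates of
$\sqrt{2/r}\,f(\,\cdot\,/\sqrt r)$ converge to $Q$ in $H^1(\R^2)$.
\end{theorem}

This confirms the form of the limit suggested by Cooper. Our results
concern the minimization problem. We do not exclude nonminimizing solitary
waves with $E\leq M$, and we prove no scattering theorem below $M$.

The variational scheme is taken from Jost--Zhu \cite{JZ}. They construct
coupled Dirac-harmonic maps by prescribing the integrals of the pullback
connection, minimizing the energy, identifying the multiplier with the
required force, and excluding harmonic minimizers. Here the prescribed
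integral is the momentum. Up to sign, the connection form of a frame of
$S^2\setminus\{-\np\}$ is
\[
 \omega=\frac{u^1du^2-u^2du^1}{1+u^3},\qquad d\omega=dA,
\]
and $P=\int u^*\omega(\partial_1)$ for localized maps omitting $-\np$.
The corresponding multiplier is the speed $v$.

We now describe the proof of Theorem~\ref{thm:ineq}. Since $\omega$ is
singular at $-\np$, we work with the curvature areas
\[
 a(s)=\int_{\{x_2>s\}}J,\qquad y(s)=\int_{\{x_2>s\}}f^2J .
\]
For $k'=(1-c)k$, there is an exact splitting
\[
 \begin{gathered}
 \tfrac12\bigl(E-2k'P+k'^2N\bigr)
 =\int\bigl(|\nabla f|^2-k^2f^4\bigr)
  +\int f^2|g^2\nabla\theta-k'e_1|^2+G_c,\\
 G_c=\frac14\int f^2|\nabla u|^2+k^2\int f^4-2k'\int_\R y\,ds .
 \end{gathered}
\]
The first term is controlled by Weinstein's inequality \cite{Weinstein},
which supplies the constant $M$. On each horizontal line, $G_c$ is a
Gross--Pitaevskii functional with momentum $y(s)$. We combine the
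dispersion curve of the dark soliton with a bound on $y'$. For a value of
$c$ determined by $\max|y|$, this gives
\[
 G_c\geq\frac{15\pi}8c^2 .
\]
The choice of $k'$ costs at most $Mc^2/2$, and the argument closes because
$M<15\pi/4$.

Section~\ref{sec:conv} fixes notation and treats the momentum.
Section~\ref{sec:ineq} proves \eqref{eq:sharp} in a quantitative form.
Sections~\ref{sec:compact}--\ref{sec:reg} construct the minimizers, and
Section~\ref{sec:final} completes the proofs.

\section{Conventions and momentum}\label{sec:conv}

\subsection{Maps and forms}

Integrals without a domain are over $\R^2$, and
$\ell_s=\R\times\{s\}$. Let $\cX=\{u\in\np+H^1:|u|=1\}$. The set $\cX_c$ of
smooth maps equal to $\np$ outside a compact set is dense in $\cX$: mollify,
project to the sphere as in \cite{SU}, and cut off. Hence
$\deg u=\frac1{4\pi}\int J$ is an integer, and $\cB$ is open in $\cX$.
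The identity
\begin{equation}\label{eq:bog}
 \tfrac12|\nabla u|^2\pm J=\tfrac12|\partial_1u\mp u\times\partial_2u|^2
\end{equation}
gives $E\geq\int|J|\geq4\pi|\deg u|$. We write
$E_i=\frac12\int|\partial_iu|^2$.

In the notation \eqref{eq:polar}, $f^2+g^2=1$ and $N=2\int f^2$. Put
\[
 j=\tfrac14(u^1\nabla u^2-u^2\nabla u^1).
\]
Where $fg>0$, we have
\begin{equation}\label{eq:polarforms}
 \tfrac14|\partial_iu|^2=\frac{(\partial_if)^2}{g^2}+f^2g^2(\partial_i\theta)^2,
 \qquad j=f^2g^2\nabla\theta,\qquad u^*\omega=2f^2d\theta .
\end{equation}
Almost everywhere on $\{fg=0\}$, $\nabla u$ vanishes. We set $j/f=0$ where
$f=0$, and $g^2\nabla\theta$ stands for $j/f^2$.

\subsection{The cubic ground state}

We use $\|\nabla Q\|_2^2=M$, $\|Q\|_4^4=2M$, the exponential decay of $Q$
and $\nabla Q$, and Weinstein's inequality \cite{Weinstein}
\begin{equation}\label{eq:GN}
 \int\phi^4\leq\frac2M\int|\nabla\phi|^2\int\phi^2,\qquad\phi\in H^1(\R^2).
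\end{equation}
We also use the compactness of optimizing sequences and the uniqueness of
$Q$ \cite{Lions,Kwong,HK}. If $\phi_n\geq0$ and
\begin{equation}\label{eq:GNcompact}
 \|\phi_n\|_2^2\to M,\qquad\|\phi_n\|_4^4\to2M,\qquad
 \limsup\|\nabla\phi_n\|_2^2\leq M,
\end{equation}
then suitable translates of $\phi_n$ converge to $Q$ in $H^1$.

For $\phi=(1+|x|^2)^{-2}$, the three integrals in \eqref{eq:GN} are
$\pi/7$, $4\pi/5$, and $\pi/3$. Therefore
\begin{equation}\label{eq:Mbound}
 M\leq\frac{56\pi}{15}<\frac{15\pi}4<4\pi .
\end{equation}
No other information on the value of $M$ is needed.

\subsection{Momentum at finite energy}

For $u\in\cX$, let $a_u(s)=\int_{\{x_2>s\}}J$. If $\deg u=0$, the
complementary half-plane contributes $-a_u(s)$, so
\begin{equation}\label{eq:abound}
 |a_u(s)|\leq E(u)/2 .
\end{equation}
Suppose that $u\in\cX_c$ omits $-\np$ on $\ell_s$. Contracting the loop
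$u|_{\ell_s}$ in $S^2\setminus\{-\np\}$ and using Stokes' theorem gives
\begin{equation}\label{eq:congruence}
 a_u(s)\equiv\int_{\ell_s}u^*\omega\pmod{4\pi}.
\end{equation}

\begin{lemma}[Areas along a line]\label{lem:slice}
For $u,w\in\cX$ and almost every $s$,
\[
 \dist\bigl(a_u(s)-a_w(s),4\pi\Z\bigr)\leq
 C\|u-w\|_{L^2(\ell_s)}
 \bigl(\|\partial_1u\|_{L^2(\ell_s)}+\|\partial_1w\|_{L^2(\ell_s)}\bigr).
\]
\end{lemma}

\begin{proof}
By density, assume $u,w\in\cX_c$. Denote the right side by $Cb$. Then
$\sup_{\ell_s}|u-w|^2\leq b$. If $b\geq1$, the estimate holds with
$C=2\pi$. Otherwise, join the two loops by the radial projection $H$ of
$(1-t)u+tw$. We have $|\partial_tH|\leq C|u-w|$ and
$|\partial_1H|\leq C(|\partial_1u|+|\partial_1w|)$, so $H$ sweeps out area
at most $Cb$. The two half-plane maps and $H$ form a map of a closed
surface, whose signed area lies in $4\pi\Z$.
\end{proof}

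If $u\in\cB$ and $E(u)\leq\epsilon<8\pi$, then \eqref{eq:abound} gives
$|a_u|\leq C_\epsilon\dist(a_u,4\pi\Z)$. Taking $w=\np$ yields
\begin{equation}\label{eq:atail}
 |a_u(s)|\leq C_\epsilon\|u-\np\|_{L^2(\ell_s)}\|\partial_1u\|_{L^2(\ell_s)}.
\end{equation}
Thus $a_u\in L^1(\R)$, and we define
\[
 P(u)=\int_\R a_u(s)\,ds,\qquad u\in\cB .
\]
This agrees with $\int x_2J$ when $u-\np$ has compact support. It is
invariant under translations and changes sign under $x_1\mapsto-x_1$.
Dilation by $t$ multiplies $P$ by $t$ and $N$ by $t^2$. The stretched map
$u^\tau(x)=u(x_1,x_2/\tau)$ satisfies
\begin{equation}\label{eq:stretch}
 E(u^\tau)=\tau E_1(u)+\tau^{-1}E_2(u),\qquad K(u^\tau)=\tau K(u),
\end{equation}
the second formula applying when $u^\tau\in\cB$.

\begin{lemma}[Continuity of the momentum]\label{lem:cont}
Let $u_n\in\cB$, $E(u_n)\leq\epsilon<8\pi$, and $\|u_n-u\|_2\to0$. Then
$u\in\cB$ and $P(u_n)\to P(u)$.
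\end{lemma}

\begin{proof}
The convergence is weak in $H^1$. Hence the integrals of both expressions
\eqref{eq:bog} over any half-plane are lower semicontinuous. Fix $s$, and
let $d$ be a limit point of $a_{u_n}(s)-a_u(s)$. On the lower half-plane,
the corresponding limit is $-d-4\pi\deg u$. Choosing the sign separately on
the two half-planes gives
\[
 8\pi>\epsilon\geq E(u)+|d|+|d+4\pi\deg u|\geq8\pi|\deg u| .
\]
Thus $\deg u=0$ and $|d|<4\pi$. By Lemma~\ref{lem:slice},
$\dist(a_{u_n}-a_u,4\pi\Z)\to0$ in $L^1(\R)$. Every subsequence therefore
has a further subsequence along which $a_{u_n}\to a_u$ almost everywhere.
These functions are uniformly bounded, and their integrals over $|s|>R$
are uniformly small by \eqref{eq:atail}. Hence they converge in $L^1(\R)$.
\end{proof}

\begin{lemma}[Maps that are small in $L^4$]\label{lem:vanish}
Let $0<\eta\leq1$ and $u\in\cB\cap\cX_c$ with $E(u)<8\pi-2\pi\eta^2$. Then
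\[
 |P(u)|\leq(1-\eta^2/4)^{-1/2}\sqrt{N(u)E(u)}+C\eta^{-3}\|u-\np\|_4^2 .
\]
\end{lemma}

\begin{proof}
Suppose that $u(\ell_s)$ lies in the cap $\{|u-\np|\leq\eta\}$, whose area
is $\pi\eta^2$. Contract this loop inside the cap. The two half-planes then
give maps of degrees $d$ and $-d$. If $d\neq0$, both half-planes cover the
complement of the cap, which contradicts the energy bound. Hence equality
holds in \eqref{eq:congruence}. Since $|\omega|=f/g$,
\[
 |a_u(s)|\leq(4-\eta^2)^{-1/2}\int_{\ell_s}|u-\np|\,|\partial_1u|\,dx_1 .
\]
The Cauchy--Schwarz inequality bounds the contribution of these lines by
the first term in the statement. On every other line,
$\eta^3\leq\frac32\int_{\ell_s}|u-\np|^2|\partial_1u|\,dx_1$. The set of
such $s$ has measure at most $C\eta^{-3}\|u-\np\|_4^2$, and
$|a_u|\leq4\pi$ on it.
\end{proof}

\section{Curvature areas and the sharp inequality}\label{sec:ineq}

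For $u\in\cB\cap\cX_c$, set $y(s)=\int_{\{x_2>s\}}f^2J$. Since
$\partial_1j_2-\partial_2j_1=\frac12u^3J=(\frac12-f^2)J$, we have
\begin{equation}\label{eq:ay}
 \frac12a_u(s)=y(s)+\int_{\ell_s}j_1\,dx_1,\qquad
 \frac12P(u)=\int_\R y\,ds+\int j_1 .
\end{equation}
In particular, $y$ is smooth with compact support, and $\int f^2J=0$. As in
\eqref{eq:abound},
\begin{equation}\label{eq:ybound}
 y_*:=\max|y|\leq E(u)/2 .
\end{equation}

\subsection{A weighted isoperimetric inequality}

Define $\cL$ on $[0,2\pi]$ by
\begin{equation}\label{eq:L}
 \cL(2\beta-\sin2\beta)=\tfrac83\sin^3\beta,\qquad0\leq\beta\leq\pi .
\end{equation}
Then $\cL'=2\cos\beta$ and $\cL''=-1/(2\sin\beta)$. The function is
concave, symmetric about $\pi$, and has maximum $\cL(\pi)=8/3$. Extend it
to an even $2\pi$-periodic function.

Up to normalization, $\cL$ is the energy--momentum curve of the
one-dimensional Gross--Pitaevskii dark soliton. The next proof adapts the
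minimum-modulus argument for that problem; see \cite{BGS}.

\begin{lemma}[Weighted length of a loop]\label{lem:loop}
For $u\in\cB\cap\cX_c$ and every $s$,
\[
 \int_{\ell_s}f^3|\partial_1u|\,dx_1\geq\cL(y(s)).
\]
\end{lemma}

\begin{proof}
Write $\min_{\ell_s}g=\cos\beta$ with $0\leq\beta\leq\pi/2$. Along the
line, $g$ passes from $1$ to $\cos\beta$ and back. If $\beta=\pi/2$, then
$f^3|\partial_1u|\geq2f^2|\partial_1g|$ gives the lower bound
$4\int_0^1(1-g^2)\,dg=8/3$, which suffices.

Otherwise, the loop omits $-\np$. Put
\[
 \alpha=\tfrac12u^*\omega(\partial_1)-j_1=f^4\partial_1\theta,\qquad
 \tilde y=\int_{\ell_s}\alpha\,dx_1 .
\]
By \eqref{eq:congruence} and \eqref{eq:ay}, $\tilde y\equiv y(s)\pmod{2\pi}$.
Equation~\eqref{eq:polarforms} and the Cauchy--Schwarz inequality give
\[
 f^3|\partial_1u|=2\sqrt{f^4(\partial_1g)^2+g^2\alpha^2}
 \geq2|\alpha|\cos\beta+2(1-g^2)\sqrt{1-\frac{\cos^2\beta}{g^2}}\;|\partial_1g| .
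\]
With $y_\beta=2\beta-\sin2\beta$, direct integration yields
\[
 4\int_{\cos\beta}^1(1-g^2)\sqrt{1-\frac{\cos^2\beta}{g^2}}\,dg
 =4\sin\beta-4\beta\cos\beta-\tfrac43\sin^3\beta
 =\cL(y_\beta)-2y_\beta\cos\beta .
\]
Consequently,
\[
 \int_{\ell_s}f^3|\partial_1u|\,dx_1
 \geq\cL(y_\beta)+2\cos\beta\,(|\tilde y|-y_\beta).
\]
The right side is the tangent line of $\cL$ at $y_\beta$, evaluated at
$|\tilde y|$. By concavity, this line lies above $\cL$ on $[0,\pi]$. Its
slope is nonnegative, so it lies above $\cL(\pi)=\max\cL$ on
$[\pi,\infty)$. The right side is therefore at least
$\cL(\tilde y)=\cL(y(s))$.
\end{proof}

\begin{lemma}[Two lower bounds for $\cL$]\label{lem:L}
We have $\cL(y)\geq2y\sigma_1(y)$ on $[0,\pi]$ and
$\cL(y)\geq2y\sigma_2(y)$ on $[0,2\pi]$, where
\[
 \sigma_1(y)=1-\Bigl(\frac{y^2}{50}\Bigr)^{1/3},\qquad
 \sigma_2(y)=\frac8{3\pi}\Bigl(1-\frac y{2\pi}\Bigr).
\]
\end{lemma}

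\begin{proof}
Let $\beta(y)$ be defined by $y=2\beta-\sin2\beta$. The function
$3y-8\sin\beta(1-\cos\beta)$ vanishes at $\beta=0$ and has
$\beta$-derivative $4(1-\cos\beta)^2$. It is thus nonnegative, which says
that $y^{-2/3}(1-\cos\beta(y))$ is nondecreasing. Since
\[
 1-\frac{\cL(y)}{2y}=\int_0^1\bigl(1-\cos\beta(ty)\bigr)\,dt,
\]
the function $y^{-2/3}(1-\cL(y)/2y)$ is also nondecreasing. The first bound
now follows from its value at $y=\pi$, because
$(1-\frac4{3\pi})^3<0.58^3<\pi^2/50$.

For the second bound, consider $F(y)=\cL(y)-\frac8{3\pi^2}y(2\pi-y)$. By
symmetry, it suffices to work on $[0,\pi]$. We have
$F(0)=F(\pi)=F'(\pi)=0$. The derivative
$F''=\frac{16}{3\pi^2}-\frac1{2\sin\beta}$ increases from $-\infty$ to a
positive number. Hence $F\geq0$ on the interval of convexity ending at
$\pi$. On the remaining interval, $F$ is concave with nonnegative end values.
\end{proof}

\subsection{Integration over the lines}

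For $k>0$ and $0\leq c\leq1$, set
\[
 G_c=\frac14\int f^2|\nabla u|^2+k^2\int f^4-2(1-c)k\int_\R y\,ds .
\]

\begin{proposition}[The Gross--Pitaevskii part]\label{prop:GP}
Let $u\in\cB\cap\cX_c$ and $E(u)<4\pi$. There is $c\in[0,1)$ such that
$G_c\geq\frac{15\pi}8c^2$ for every $k>0$.
\end{proposition}

\begin{proof}
By \eqref{eq:ybound}, $y_*<2\pi$. If $y_*=0$, take $c=0$. Otherwise, let
$\sigma=\sigma_1$ if $y_*\leq\pi$, and $\sigma=\sigma_2$ if $y_*>\pi$. This
function is positive and decreasing on $[0,y_*]$. Define $c$ by
$1-c=\sigma(y_*)$.

\emph{Reduction to one integral.}
Put
\[
 X=\frac14\int_{\ell_s}f^2|\partial_1u|^2dx_1,\qquad
 Z=\frac14\int_{\ell_s}f^2|\partial_2u|^2dx_1,\qquad
 Y=\int_{\ell_s}f^4dx_1 .
\]
Lemma~\ref{lem:loop} and $|J|\leq|\partial_1u||\partial_2u|$ give
\[
 \cL(y)\leq2\sqrt{XY},\qquad
 |y'|=\Bigl|\int_{\ell_s}f^2J\,dx_1\Bigr|\leq4\sqrt{XZ}.
\]
Therefore, for every $\vartheta\in[0,1]$,
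\[
 X+Z+k^2Y\geq2\sqrt{XZ+k^2XY}\geq\sqrt{\tfrac14y'^2+k^2\cL(y)^2}
 \geq\tfrac12|y'|\sqrt{1-\vartheta^2}+k\vartheta\cL(y).
\]
Take $\vartheta=(1-c)/\sigma(|y|)$. By Lemma~\ref{lem:L}, the last term is
at least $2(1-c)k|y|$. Since $|y|$ passes from $0$ to $y_*$ and back,
integration in $s$ gives
\begin{equation}\label{eq:Gint}
 G_c\geq\int_0^{y_*}\sqrt{1-\frac{(1-c)^2}{\sigma(y)^2}}\,dy .
\end{equation}

\emph{The case $y_*\leq\pi$.}
Substitute $y=\sqrt{50}\,(ct)^{3/2}$, so that $\sigma=1-ct$. The integral in
\eqref{eq:Gint} becomes
\[
 \frac32\sqrt{50}\,c^2\int_0^1\sqrt{t(1-t)}\,\psi(t)\,dt,\qquad
 \psi(t)=\frac{\sqrt{2-c-ct}}{1-ct}.
\]
We claim that $\psi(t)\psi(1-t)\geq2$. With $w=c^2t(1-t)\in[0,c^2/4]$, this
is the inequality
\[
 2(1-c)(2-c)+w\geq4(1-c+w)^2 .
\]
The left side is affine in $w$ and the right side is convex, so we check
the endpoints. They reduce to $2-c\geq2(1-c)$ and
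$2-\frac32c\geq2(1-\frac c2)^2$, which hold for $0\leq c\leq1$. Thus
$\psi(t)+\psi(1-t)\geq2\sqrt2$. Since $\int_0^1\sqrt{t(1-t)}\,dt=\pi/8$,
\[
 G_c\geq\frac32\sqrt{50}\cdot\sqrt2\cdot\frac\pi8\,c^2=\frac{15\pi}8c^2 .
\]

\emph{The case $y_*>\pi$.}
Put $z=1-y_*/(2\pi)\in(0,\frac12)$, so that $c=1-\frac{8z}{3\pi}$. The
integral in \eqref{eq:Gint} equals $2\pi D(z)$, where
$D(z)=\sqrt{1-z^2}-z\arccos z$. We have $D(0)=1$, $D'(0)=-\pi/2$, and
$D''\geq1$. Hence
\[
 D(z)-\frac{15}{16}c^2\geq\frac1{16}+\Bigl(\frac5\pi-\frac\pi2\Bigr)z
 -\Bigl(\frac{20}{3\pi^2}-\frac12\Bigr)z^2\geq\frac1{16}-\frac{z^2}4>0 ,
\]
where we used $9<\pi^2<10$.
\end{proof}

\subsection{The energy estimate}

For $u\in\cB$ and $k\geq0$, set
\[
 I_k=\int\bigl(|\nabla f|^2-k^2f^4\bigr),\qquad
 \cD_k=\int\Bigl|\frac jf-kfe_1\Bigr|^2=\int f^2|g^2\nabla\theta-ke_1|^2 .
\]

\begin{proposition}[Quantitative inequality]\label{prop:master}
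Let $u\in\cB$ be nonconstant with $E(u)<4\pi$. Suppose that
$0<k\leq P(u)/N(u)$ and $\lambda:=k^2N(u)<15\pi/4$. Then
\begin{equation}\label{eq:master}
 E(u)\geq\lambda+2I_k+\delta(r^2+\cD_k),\qquad2I_k\geq(M-\lambda)r,
\end{equation}
where $\delta=\frac1{76}\min\{\frac\lambda2,\frac{15\pi}4-\lambda\}>0$.
\end{proposition}

\begin{proof}
By \eqref{eq:GN}, $2\int|\nabla f|^2\geq Mr$. Also $2k^2\int f^4=\lambda r$.
This proves the second inequality. For the first, assume initially that
$u\in\cX_c$.

\emph{Splitting the energy.}
Multiplying the first formula of \eqref{eq:polarforms} by $g^2=1-f^2$ gives
\[
 \tfrac14|\nabla u|^2=|\nabla f|^2+\frac{|j|^2}{f^2}+\tfrac14f^2|\nabla u|^2
 \qquad\text{a.e.}
\]
Let $b\in[0,1]$ and $k'=(1-b)k$. Together with \eqref{eq:ay}, this yields
\[
 \tfrac12\bigl(E-2k'P+k'^2N\bigr)=I_k+\cD_{k'}+G_b .
\]
Since $P\geq kN$, we have $2k'P-k'^2N\geq\lambda(1-b^2)$. Thus
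\begin{equation}\label{eq:split}
 E\geq\lambda+2I_k+2\cD_{k'}+2G_b-\lambda b^2 .
\end{equation}

\emph{The choice of $b$.}
Take $c$ from Proposition~\ref{prop:GP}. If $c\geq r/8$, let $b=c$. Then
$2G_b-\lambda b^2\geq(\frac{15\pi}4-\lambda)b^2$. If $c<r/8$, let
$b=r/2\leq1/2$. The function $b\mapsto G_b$ is affine, $G_c\geq0$, and
$G_1\geq k^2\int f^4=\lambda r/2$. Hence
\[
 2G_b\geq\frac{b-c}{1-c}\,\lambda r\geq\frac38\lambda r^2=\frac32\lambda b^2 .
\]
In both cases,
\[
 b\geq r/8,\qquad2G_b-\lambda b^2\geq76\,\delta b^2 .
\]
Moreover, $\cD_k\leq2\cD_{k'}+\lambda b^2$ and $\lambda<12$. Therefore
$r^2+\cD_k\leq2\cD_{k'}+76b^2$. Since $\delta\leq1$, \eqref{eq:split} gives
the first inequality.

\emph{Approximation.}
In general, choose $u_n\in\cB\cap\cX_c$ converging to $u$ in $H^1$, with
$u_n$ and $\nabla u_n$ converging almost everywhere. By
Lemma~\ref{lem:cont}, $k_n=\min\{k,P(u_n)/N(u_n)\}\to k$. The quantities
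$E$, $N$, and $\int f^4$ converge. The integral $\int|\nabla f|^2$ is
weakly lower semicontinuous, and Fatou's lemma on $\{f>0\}$ applies to
$\cD_{k_n}(u_n)$. The inequality passes to the limit.
\end{proof}

\begin{proof}[Proof of \eqref{eq:sharp}]
The assertion is immediate if $P(u)=0$ or $E(u)\geq4\pi$. Otherwise,
reflect so that $P(u)>0$, and choose $k>0$ with
$\lambda=k^2N(u)=\min\{K(u),M\}$. Then $k\leq P(u)/N(u)$, and
$\lambda<15\pi/4$ by \eqref{eq:Mbound}. Proposition~\ref{prop:master} gives
$E(u)\geq\lambda+\delta r^2>\lambda$.
\end{proof}

\section{Trial maps and compactness}\label{sec:compact}

\subsection{Trial maps}

The two families below are the spin-wave packets and
skyrmion--antiskyrmion pairs discussed in \cite{Cooper}.

\begin{lemma}[Upper bounds]\label{lem:trial}
\leavevmode
\begin{enumerate}
\item For $0<\kappa<8\pi$ and small $\epsilon>0$, there is $u\in\cB$ with
$P(u)=N(u)=\kappa$ and
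\begin{equation}\label{eq:trial}
 E(u)=\kappa-\frac{\kappa(\kappa-M)}M\epsilon^2+O(\epsilon^4),
\end{equation}
locally uniformly in $\kappa$.
\item The functional $K$ is unbounded on $\cB\setminus\{\np\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), take $\theta=x_1$ and $f=\epsilon\sqrt{\kappa/(2M)}\,Q(\epsilon x)$
in \eqref{eq:polar}. This map stays close to $\np$, so it has degree zero.
Stokes' theorem gives $P=\int u^*\omega(\partial_1)=2\int f^2=\kappa$. By
\eqref{eq:polarforms},
\[
 E=\kappa+2\int\Bigl(\frac{|\nabla f|^2}{1-f^2}-f^4\Bigr),
\]
which is \eqref{eq:trial}.

For (ii), let $\chi$ be a radial cutoff equal to one on $B_1$ and supported
in $B_2$. For $0<b\leq1$ and $L\geq4$, set
\[
 w=\frac{b\,\chi(x/L)}{x_1+i(|x_2|-1)},\qquad
 u=\Bigl(\frac{2w}{1+|w|^2},\frac{1-|w|^2}{1+|w|^2}\Bigr).
\]
This map is even in $x_2$, hence has degree zero. Without the cutoff, its
energy density on $\{x_2>0\}$ is $4b^2(b^2+|x-e_2|^2)^{-2}$. That function
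has integral $4\pi$ over the plane, and at least $c_0b^2$ over $\{x_2<0\}$,
where $c_0>0$ is absolute. The cutoff adds at most $Cb^2L^{-2}$ to the
energy. For a fixed large $L$, we therefore have $u\in\cB$ for all $b$.

As $b\to0$, $N(u)\to0$ by dominated convergence. Up to a common sign, $J$
converges to $4\pi(\delta_{e_2}-\delta_{-e_2})$ as a measure. Hence
$|P(u)|\to8\pi$ and $K(u)\to\infty$.
\end{proof}

\subsection{Attainment of a relaxed minimum}

Fix $\kappa>M$ for the rest of this section and the next. Set
\begin{equation}\label{eq:mu}
 \mu=\inf\{E(u):u\in\cB,\ u\not\equiv\np,\ K(u)\geq\kappa\}.
\end{equation}
Inequality \eqref{eq:sharp} and Lemma~\ref{lem:trial} give
\begin{equation}\label{eq:mubounds}
 M\leq\mu<\min\{\kappa,8\pi\}.
\end{equation}

\begin{lemma}[Maps of smaller energy]\label{lem:smaller}
If $u\in\cB$ and $0<E(u)<\mu$, then $P(u)^2<\frac\kappa\mu N(u)E(u)$.
\end{lemma}

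\begin{proof}
We may assume $P(u)\neq0$. By \eqref{eq:mu}, $\tau=\kappa/K(u)>1$. Either
$u^\tau$ is admissible in \eqref{eq:mu}, or $E(u^\tau)\geq8\pi$. In both
cases $\mu\leq E(u^\tau)$. Since $u-\np$ is a nonzero $L^2$ function,
$E_2(u)>0$. Thus \eqref{eq:stretch} gives $\mu<\tau E(u)$.
\end{proof}

\begin{proposition}[Attainment]\label{prop:attain}
The infimum \eqref{eq:mu} is attained.
\end{proposition}

\begin{proof}
We use concentration--compactness \cite{Lions}. By dilation, reflection,
density, and Lemma~\ref{lem:cont}, there are $u_n\in\cB\cap\cX_c$ with
\[
 N(u_n)\to1,\qquad\liminf P(u_n)\geq\sqrt\kappa,\qquad E(u_n)\to\mu .
\]

\emph{A nonconstant weak limit.}
By \eqref{eq:mubounds}, Lemma~\ref{lem:vanish} with small $\eta$ gives
$\liminf\|u_n-\np\|_4>0$. Recall that
\[
 \|\phi\|_4^4\leq C\sup_S\|\phi\|_{L^2(S)}^2\,\|\phi\|_{H^1}^2,
\]
where $S$ ranges over unit squares. After translation and extraction,
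$u_n$ therefore converges weakly in $H^1$ and strongly in
$L^2_{\mathrm{loc}}$ to some $u\in\cX$ with $E(u)>0$.

\emph{Cutting along a circle.}
Choose $L_n\to\infty$ with $\|u_n-u\|_{L^2(B_{2L_n})}\to0$. Then choose
$\rho_n\in(L_n,2L_n)$ with
\[
 \int_{\partial B_{\rho_n}}\bigl(|u_n-\np|^2+|\nabla u_n|^2\bigr)\to0 .
\]
In particular, $u_n\to\np$ uniformly on these circles. Let $z_n$ be the
radial projection to $S^2$ of
\[
 \np+\bigl(1-\bigl||x|-\rho_n\bigr|\bigr)_+\bigl(u_n(\rho_nx/|x|)-\np\bigr).
\]
Then $z_n\to\np$ in $H^1$. Hence $z_n\in\cB$ for large $n$, and
$P(z_n)\to0$. Let $u_n'$ equal $u_n$ on $B_{\rho_n}$ and $z_n$ outside. Let
$u_n''$ equal $z_n$ on $B_{\rho_n}$ and $u_n$ outside. For each of the
functionals $\mathcal F=E$, $N$, $\deg$, and $a_{\bullet}(s)$,
\begin{equation}\label{eq:additive}
 \mathcal F(u_n')+\mathcal F(u_n'')=\mathcal F(u_n)+\mathcal F(z_n).
\end{equation}
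The degrees of $u_n'$ and $u_n''$ are opposite, and their energies sum to
$\mu+o(1)<8\pi$. Both degrees therefore vanish, and \eqref{eq:additive}
also holds for $P$.

\emph{No loss of energy.}
By construction, $\|u_n'-u\|_2\to0$. Lemma~\ref{lem:cont} gives $u\in\cB$
and $P(u_n')\to P(u)$. Consequently,
\[
 N(u_n'')\to1-N(u),\qquad\limsup E(u_n'')\leq\mu-E(u)<\mu .
\]
Applying Lemma~\ref{lem:smaller} to $u_n''$, we obtain
\begin{equation}\label{eq:dichotomy}
 \sqrt\kappa\leq P(u)+\sqrt{\frac\kappa\mu\,(1-N(u))(\mu-E(u))}.
\end{equation}
If $E(u)<\mu$, then $P(u)<\sqrt{\kappa N(u)E(u)/\mu}$ by the same lemma.
The Cauchy--Schwarz inequality then makes the right side of
\eqref{eq:dichotomy} smaller than $\sqrt\kappa$, a contradiction. Thus
$E(u)=\mu$ and $P(u)\geq\sqrt\kappa$. Since $N(u)\leq1$, we have
$K(u)\geq\kappa$.
\end{proof}

\section{Constrained minimizers and regularity}\label{sec:reg}

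For $u\in\cB$ and $\varphi\in C_c^\infty(\R^2,\R^3)$, let $u_t$ solve
$\partial_tu_t=\varphi\times u_t$ with $u_0=u$. Then $u_t\in\cB$ for small
$|t|$. The first variations are
\begin{equation}\label{eq:variations}
 dE=\int\sum_i\partial_i\varphi\cdot(u\times\partial_iu),\qquad
 dN=\int\varphi\cdot(\np\times u),\qquad
 dP=\int\varphi\cdot\partial_1u .
\end{equation}
The first two formulas follow by differentiation. For the third, if
$u\in\cX_c$, then
\[
 \partial_tJ(u_t)=\partial_1(\varphi\cdot\partial_2u_t)
 -\partial_2(\varphi\cdot\partial_1u_t).
\]
Hence $P(u_t)-P(u)=\int_0^t\int\varphi\cdot\partial_1u_{t'}\,dx\,dt'$. This
identity extends to $\cB$ by density and Lemma~\ref{lem:cont}.

\begin{lemma}[Regularity]\label{lem:reg}
Suppose that $u\in\cB$ satisfies $dE=v\,dP-\nu\,dN$ for every $\varphi$,
with $v,\nu\in\R$. Then $u$ is smooth and solves \eqref{eq:TW}. If
$v=\nu=0$, then $u\equiv\np$.
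\end{lemma}

\begin{proof}
By \eqref{eq:variations}, the hypothesis is the weak form of \eqref{eq:TW}.
It extends to compactly supported $\varphi\in H^1$. Taking
$\varphi=u\times\zeta$ with $\zeta\in C_c^\infty(\R^2,\R^3)$ gives
\begin{equation}\label{eq:second}
 -\Delta u=|\nabla u|^2u-v\,u\times\partial_1u+\nu(\np-u^3u).
\end{equation}
The first term is $\Omega\cdot\nabla u$, where
$\Omega^{ab}=u^a\nabla u^b-u^b\nabla u^a$ is antisymmetric and square
integrable. The other terms lie in $L^2_{\mathrm{loc}}$.

By \cite[Theorem~1.1]{ST}, an $H^1$ solution of
$-\Delta u=\Omega\cdot\nabla u+F$ on a disk, with such an $\Omega$ and with
$F\in L^p$ for some $1<p<2$, belongs to $W^{2,p}_{\mathrm{loc}}$. Taking
$p=3/2$ gives $\nabla u\in L^6_{\mathrm{loc}}$. Then \eqref{eq:second} gives
$u\in W^{2,3}_{\mathrm{loc}}$, and Schauder estimates give smoothness.

If $v=\nu=0$, then $u$ is a harmonic map of finite energy. It extends to a
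harmonic map $S^2\to S^2$ \cite{SaU}, which is holomorphic or
antiholomorphic \cite{EW}. Its degree is zero, so it is constant.
\end{proof}

\begin{proposition}[The multiplier equation]\label{prop:multiplier}
Every minimizer $u$ of \eqref{eq:mu} satisfies $K(u)=\kappa$. It is smooth
and solves \eqref{eq:TW} with
\[
 \nu=\frac{E_1(u)-E_2(u)}{N(u)},\qquad
 v=\frac{2(E_1(u)-E_2(u))}{P(u)}\neq0,\qquad\nu>\frac{v^2}4 .
\]
\end{proposition}

\begin{proof}
If $K(u)>\kappa$, then $u_t$ is admissible for small $|t|$. Thus $dE=0$,
which Lemma~\ref{lem:reg} excludes. Hence $K(u)=\kappa$.

We restore the constraint along $u_t$ by stretching with
$\tau(t)=\kappa/K(u_t)$. By \eqref{eq:stretch}, the function
$\tau(t)E_1(u_t)+\tau(t)^{-1}E_2(u_t)$ has a local minimum at $t=0$.
Differentiation gives
\[
 dE+(E_1-E_2)\Bigl(\frac{dN}N-\frac{2\,dP}P\Bigr)=0 .
\]
Lemma~\ref{lem:reg} now gives smoothness, the equation, and $E_1\neq E_2$.
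If $E_1<E_2$, stretching by a factor slightly larger than one would lower
$E$ and raise $K$. Therefore $E_1>E_2$, and
\[
 \frac{4\nu}{v^2}=\frac{\kappa}{E_1-E_2}\geq\frac\kappa\mu>1 .\qedhere
\]
\end{proof}

\section{The existence criterion and the transition}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
Inequality \eqref{eq:sharp} was proved in Section~\ref{sec:ineq}. If
$0<E(u)\leq M$, it forces $K(u)<E(u)$, that is, $P^2<NE$. For $\kappa>M$
arbitrarily close to $M$, Lemma~\ref{lem:trial}(i) gives maps with
$E<\kappa=K$. Thus the constant $M$ is optimal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\kappa\leq M$. By \eqref{eq:sharp}, every map admissible in
\eqref{eq:m} has $E>\kappa$. Letting $\epsilon\to0$ in \eqref{eq:trial}
gives $m(\kappa)\leq\kappa$. This proves (i).

Let $\kappa>M$. Propositions~\ref{prop:attain} and \ref{prop:multiplier}
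show that $m(\kappa)=\mu$, that this infimum is attained, and that
\eqref{eq:m} and \eqref{eq:mu} have the same minimizers. The upper bound on
$m(\kappa)$ is \eqref{eq:mubounds}. The lower bound follows by applying
\eqref{eq:sharp} to a minimizer. The remaining assertions are in
Proposition~\ref{prop:multiplier}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transition}]
Restrict $\kappa$ to an interval $(M,\kappa_0)$ with $\kappa_0<15\pi/4$.
A ground state with $P=N=\kappa$ has $E<\kappa<4\pi$. Apply
Proposition~\ref{prop:master} with $k=1$ and $\lambda=\kappa$. The constant
$\delta$ is bounded below on this interval, and
\begin{equation}\label{eq:final}
 0<\kappa-m(\kappa)\leq-2I_1-\delta(r^2+\cD_1)
 \leq(\kappa-M)r-\delta(r^2+\cD_1).
\end{equation}
Consequently,
\[
 r\leq\frac{\kappa-M}\delta,\qquad
 \kappa-m(\kappa)\leq\frac{(\kappa-M)^2}{4\delta},\qquad
 \cD_1\leq\frac{(\kappa-M)r}\delta .
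\]
In \eqref{eq:trial}, take $\epsilon^2$ to be a small fixed multiple of
$\kappa-M$. This gives $\kappa-m(\kappa)\geq C^{-1}(\kappa-M)^2$. Then
\eqref{eq:final} yields $r\geq C^{-1}(\kappa-M)$, and hence
$\cD_1\leq Cr^2$.

Finally, put $\phi=\sqrt{2/r}\,f(\,\cdot\,/\sqrt r)$. Inequality
\eqref{eq:final} also gives $I_1<0$, so that
$\int|\nabla f|^2<\int f^4=r\kappa/2$. Therefore
\[
 \|\phi\|_2^2=\kappa,\qquad\|\phi\|_4^4=2\kappa,\qquad
 \|\nabla\phi\|_2^2<\kappa .
\]
Along any sequence $\kappa\downarrow M$, these functions satisfy
\eqref{eq:GNcompact}. Suitable translates therefore converge to $Q$ in
$H^1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BIKT1}
I.~Bejenaru, A.~D.~Ionescu, C.~E.~Kenig, and D.~Tataru,
\emph{Global Schr\"odinger maps in dimensions $d\geq2$: small data in the
critical Sobolev spaces},
Ann. of Math. (2) \textbf{173} (2011), 1443--1506.

\bibitem{BIKT2}
I.~Bejenaru, A.~D.~Ionescu, C.~E.~Kenig, and D.~Tataru,
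\emph{Equivariant Schr\"odinger maps in two spatial dimensions},
Duke Math. J. \textbf{162} (2013), 1967--2025.

\bibitem{BGS}
F.~B\'ethuel, P.~Gravejat, and J.-C.~Saut,
\emph{Existence and properties of travelling waves for the
Gross--Pitaevskii equation},
Contemp. Math. \textbf{473} (2008), 55--103.

\bibitem{CH}
P.-H.~Chung and D.~Han,
\emph{Nonscattering relative solitary waves below $4\pi$ for
two-dimensional Schr\"odinger maps},
arXiv:2612.05966, 2026.

\bibitem{Cooper}
N.~R.~Cooper,
\emph{Solitary waves of planar ferromagnets and the breakdown of the
spin-polarized quantum Hall effect},
Phys. Rev. Lett. \textbf{80} (1998), 4554--4557. arXiv:cond-mat/9801160.

\bibitem{EW}
J.~Eells and J.~C.~Wood,
\emph{Restrictions on harmonic maps of surfaces},
Topology \textbf{15} (1976), 263--266.

\bibitem{HK}
T.~Hmidi and S.~Keraani,
\emph{Blowup theory for the critical nonlinear Schr\"odinger equations revisited},
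Int. Math. Res. Not. (2005), no.~46, 2815--2828.

\bibitem{JZ}
J.~Jost and J.~Zhu,
\emph{A complete existence criterion for coupled Dirac-harmonic maps from
tori to surfaces},
arXiv:2611.38279, 2026.

\bibitem{JLW}
R.~Juneman, Z.~Li, and J.~Wei,
\emph{Finite-energy travelling waves for the easy-plane Landau--Lifshitz equation},
arXiv:2610.41470, 2026.

\bibitem{Kwong}
M.~K.~Kwong,
\emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$},
Arch. Rational Mech. Anal. \textbf{105} (1989), 243--266.

\bibitem{Lions}
P.-L.~Lions,
\emph{The concentration-compactness principle in the calculus of
variations. The locally compact case, I, II},
Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{1} (1984),
109--145, 223--283.

\bibitem{PT}
N.~Papanicolaou and T.~N.~Tomaras,
\emph{Dynamics of magnetic vortices},
Nuclear Phys. B \textbf{360} (1991), 425--462.

\bibitem{SaU}
J.~Sacks and K.~Uhlenbeck,
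\emph{The existence of minimal immersions of $2$-spheres},
Ann. of Math. (2) \textbf{113} (1981), 1--24.

\bibitem{SU}
R.~Schoen and K.~Uhlenbeck,
\emph{Boundary regularity and the Dirichlet problem for harmonic maps},
J. Differential Geom. \textbf{18} (1983), 253--268.

\bibitem{ST}
B.~Sharp and P.~Topping,
\emph{Decay estimates for Rivi\`ere's equation, with applications to
regularity and compactness},
Trans. Amer. Math. Soc. \textbf{365} (2013), 2317--2339.

\bibitem{Tataru}
D.~Tataru,
\emph{Schr\"odinger maps},
Journ\'ees \'equations aux d\'eriv\'ees partielles, 2012.

\bibitem{TW}
J.~Tjon and J.~Wright,
\emph{Solitons in the continuous Heisenberg spin chain},
Phys. Rev. B \textbf{15} (1977), 3470--3476.

\bibitem{Wei}
X.~Wei,
\emph{Non-scattering Schr\"odinger maps below the harmonic-map energy},
arXiv:2612.00980, 2026.

\bibitem{Weinstein}
M.~I.~Weinstein,
\emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates},
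Comm. Math. Phys. \textbf{87} (1983), 567--576.

\end{thebibliography}
\end{document}
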